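# Aggregation with Chipping on Transitive Graphs: Subcritical, Critical and Condensed Regimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the chipping model of Majumdar, Krishnamurthy and Barma, in which piles of particles hop and merge at rate one and single particles break off at rate $w$. Its stationary law is not known explicitly. In 2001, Rajesh and Majumdar argued that the model condenses at density $\rho_c=\sqrt{1+w}-1$ in every dimension. We prove this for every growing sequence of connected vertex-transitive graphs.

Up to density $\rho_c$, all but a vanishing fraction of the mass lies in piles of bounded size. Above $\rho_c$, the whole excess collects in a single pile. On $\mathbb Z^d$, a translation-invariant stationary law of density $r<\infty$ exists exactly when $r\le\rho_c$, and it is unique. For $d\ge2$, the critical law has no finite moment of order greater than two. When the degree grows, we find the limiting pile distribution explicitly, and it has the predicted critical exponent $5/2$.

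The proof brings the transform method of queueing theory to a spatial system. We set the drift of an exponential test function to zero, and close the resulting equation by a weak State Space Collapse that requires only a first moment.

## 1 Introduction

Polymers in solution, droplets in an aerosol and platoons of vehicles all grow by merging and shrink by shedding small pieces. When merging wins, a positive fraction of the material can end up in one cluster. This is called condensation. Its mathematical theory is well developed for systems with product-form stationary laws, such as the zero-range process [2, 5]. Much less is known when no formula for the stationary law is available.

A standard example of the latter kind is the chipping model [12]. Each site of a graph holds a pile of particles. At rate one, the pile moves to a random neighbour and merges with the pile there. At rate $w$, one of its particles makes such a move alone. Equivalently, this is a closed network of single-server queues with service rate $w$, in which whole queues are also transferred at rate one.

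We address the following question: *At what density does the chipping model condense on a large graph, and where does the mass go?* The threshold and the size of the condensate turn out to be the same on all transitive graphs.

### 1.1 Main Contributions

Consider the stationary system with $N$ particles on a connected vertex-transitive graph with $n$ sites. Let $n\to\infty$ and $N/n\to\rho$, and put $\sigma(r)=r(w-r)/(w(1+r))$.

1. **Subcritical regime.** For $\rho<\rho_c$, a site is occupied with limiting probability $\sigma(\rho)$, and the pile sizes are uniformly integrable.

2. **Critical regime.** At $\rho=\rho_c$ there is still no condensate. However, on tori of any fixed dimension $d\ge2$, the limiting pile size has infinite $p$-th moment for every $p>2$.

3. **Condensed regime.** For $\rho>\rho_c$, one pile holds $(\rho-\rho_c+o(1))n$ particles. The other piles are uniformly integrable and carry density $\rho_c$.

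| | $\rho<\rho_c$ | $\rho=\rho_c$ | $\rho>\rho_c$ |
|---|---|---|---|
| Occupation probability | $\sigma(\rho)$ | $\rho_c^2/w$ | $\rho_c^2/w$ |
| Largest pile divided by $n$ | $0$ | $0$ | $\rho-\rho_c$ |
| Local limit on tori | $\nu_\rho$ | $\nu_{\rho_c}$ | $\nu_{\rho_c}$ |
| Limiting tail for growing degree | exponential | $k^{-3/2}$ | $k^{-3/2}$ |

*Table 1. Limits in the three regimes. The laws $\nu_r$ are characterized in Theorem 2.*

These results settle the phase diagram. They do not settle the further conjecture of [15] that the critical exponent equals $5/2$ in every fixed dimension. In that direction we prove only the moment bound above.

### 1.2 Summary of Our Techniques

We follow the strategy that Jhunjhunwala, Zubeldia and Maguluri [8] used for load balancing with abandonment, which builds on the transform method of [7]. There, the zero drift of an exponential function gives an equation with an unknown term for unused service. A weak State Space Collapse (SSC) then reduces the equation to one dimension. In our setting, the unknown term is the probability that a site is empty.

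1. **Transform equation.** We use the test function $(1-z^m)/(1-z)$ of the pile size $m$. It is bounded, so it does not see the condensate as $n\to\infty$. As $z\uparrow1$, it recovers the remaining mass.

2. **State Space Collapse.** The transform equation involves a correlation between neighbouring sites. A second test function converts this into a correlation between distant sites. We deduce that the occupation probability is at most $\sigma$ of the uncondensed density, minus a penalty for fluctuations of that density. An exact quadratic identity and monotonicity give the matching lower bound.

3. **Heavy tails from a vanishing derivative.** Since $\sigma'(\rho_c)=0$, the last particles added to a critical system are rarely chipped. Many piles must therefore stay nonempty for a long time. The randomness of their service forces such piles to be large.

### 1.3 Related Work

The lattice model was introduced by Majumdar, Krishnamurthy and Barma [12]. They solved its mean-field approximation, which gives the value $\rho_c$, the generating function in Theorem 2(c), and the exponent $5/2$. Related rate equations had been studied by Krapivsky and Redner [9].

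The closest work is that of Rajesh and Majumdar [15]. They found the exact identity (7) below on tori. From it they derived $\rho_c$ in every dimension, assuming a low-density phase with bounded second moment and a high-density phase consisting of one aggregate on a critical background. The identity itself bounds the occupation probability only from below, and does not exclude condensation at arbitrarily low density. We prove the missing upper bound and obtain the structure of the phases as a consequence. We know of no earlier proof of this phase diagram in any fixed dimension.

Rafferty, Chleboun and Grosskinsky [14] showed that, in their product-form setting, homogeneous systems that condense at a finite density cannot be monotone. They pointed to the chipping model as a monotone system outside that setting. Our results confirm that it condenses in the thermodynamic limit.

The absence of macroscopic fluctuations needs proof in such models, since related aggregation–shattering equations are observed to oscillate [13]. Our uniqueness argument adapts the discrepancy coupling of Liggett [11] and Andjel [1].

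### 1.4 Basic Notations

A *graph* is either a finite connected simple vertex-transitive graph with $n\ge2$ sites, or $\mathbb Z^d$, in which case $n=\infty$. Its *symmetries* are its automorphisms in the first case and translations in the second. We fix a site $o$. Let $P$ be the transition matrix of simple random walk, and set
$$\Delta=P-I,\qquad P_t=e^{t\Delta},\qquad \delta(t)=P_t(o,o).$$

A *field* is a family $f=(f_x)$ of functions of the configuration that is equivariant under symmetries. Products of fields are pointwise, and $\mathbb Ef$ means $\mathbb Ef_o$. Under an invariant law, the mass transport identity
$$\mathbb E\sum_vF(o,v)=\mathbb E\sum_vF(v,o)$$
holds for every equivariant $F$ that is nonnegative or absolutely summable in mean. Hence $P$ is self-adjoint for the inner product $\langle f,g\rangle=\mathbb E[fg]$, and $-\Delta$ has spectrum in $[0,2]$. Convergence in distribution is written $\Rightarrow$.

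## 2 System model

Fix $w>0$. Site $x$ holds $m_x\in\{0,1,\dots\}$ particles, and $s_x=\mathbf 1\{m_x>0\}$. Each ordered pair $(x,v)$ of neighbours carries independent Poisson processes of *hop arrows*, at rate $P(x,v)$, and *chip arrows*, at rate $wP(x,v)$. They act by
$$\text{hop: }(m_x,m_v)\mapsto(0,\,m_v+m_x),\qquad \text{chip: }(m_x,m_v)\mapsto(m_x-s_x,\,m_v+s_x).$$
Both maps are monotone. Thus ordered configurations driven by the same arrows stay ordered.

A *steady state* is a stationary law that is invariant under symmetries and has finite mean. On a finite graph, the chain with $N$ particles is irreducible, so it has exactly one steady state. For $N\le N'$, the two steady states admit an ordered coupling that is stationary and invariant.

On $\mathbb Z^d$, the state of finitely many sites at time $t$ depends on the initial state only through an almost surely finite set determined by the arrows. Hence the process is well defined, and weak limits of steady states of bounded density on growing tori are steady states. The same holds for coupled pairs. A steady state on $\mathbb Z^d$ *has density $r$* if $\mathbb E[m_o\mid\mathcal I]=r$ almost surely, where $\mathcal I$ is the translation-invariant $\sigma$-field.

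Let $\mathcal L$ be the generator, and put
$$\Gamma(F,F')=\mathcal L(FF')-F\mathcal LF'-F'\mathcal LF.$$
This is the sum, over arrows, of the rate times the product of the jumps of $F$ and $F'$. In a steady state, $\mathbb E\mathcal LF=0$. On $\mathbb Z^d$, we apply this to uniform limits of bounded local functions whose oscillations in the individual coordinates are summable.

### 2.1 Regimes of interest

Set $\rho_c=\sqrt{1+w}-1$ and $\sigma_c=\rho_c^2/w$. Since $w=\rho_c^2+2\rho_c$,
$$\sigma(r)=\frac{r(w-r)}{w(1+r)}=\sigma_c-\frac{(r-\rho_c)^2}{w(1+r)}. \tag{1}$$
The function $\sigma$ increases strictly on $[0,\rho_c]$ and has its unique maximum at $\rho_c$. It is strictly concave, with
$$\sigma(x)=\sigma(r)+\sigma'(r)(x-r)-\frac{1+w}{w(1+r)^2}\cdot\frac{(x-r)^2}{1+x}. \tag{2}$$

We consider sequences of finite systems, indexed by $j$, with $n\to\infty$ and $N/n\to\rho\in[0,\infty)$. We usually omit the index. The sequence is *subcritical*, *critical* or *condensed* according as $\rho<\rho_c$, $\rho=\rho_c$ or $\rho>\rho_c$.

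## 3 Main results

Section 3.1 gives the phase diagram and Section 3.2 the limiting distributions. Section 3.3 states the collapse result on which both rest.

### 3.1 Phase diagram

Let $M_1\ge M_2\ge\cdots$ be the pile sizes in decreasing order.

**Theorem 1.** *Consider the steady states on any sequence of finite connected vertex-transitive graphs with $n\to\infty$ and $N/n\to\rho$.*

*(a) Subcritical and critical regimes: If $\rho\le\rho_c$, then $\mathbb P(m_o>0)\to\sigma(\rho)$, the variables $m_o$ are uniformly integrable, and $M_1/n\to0$ in probability.*

*(b) Condensed regime: If $\rho>\rho_c$, then $\mathbb P(m_o>0)\to\sigma_c$ and $M_1/n\to\rho-\rho_c$ in probability. Moreover,*
$$\lim_{k\to\infty}\limsup_j\frac1n\,\mathbb E\sum_{i\ge2}M_i\mathbf 1\{M_i>k\}=0. \tag{3}$$
*In particular, $M_2/n\to0$ in probability.*

The proof is in Section 4. Intuitively, a state with no condensate must have occupation probability $\sigma(\rho)$. Adding particles cannot empty a site, so such states can exist only while $\sigma$ increases. Any further mass has to occupy a negligible fraction of the sites.

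### 3.2 Limiting distributions

**Theorem 2.**

*(a) Fixed dimension: Let $d\ge1$ and $r\in[0,\infty)$. A steady state of density $r$ on $\mathbb Z^d$ exists if and only if $r\le\rho_c$. It is then unique, and we call it $\nu_r$. The steady states on the tori $(\mathbb Z/L\mathbb Z)^d$, with $L\to\infty$ and $N/L^d\to\rho$, converge locally to $\nu_{\min(\rho,\rho_c)}$.*

*(b) Critical tail: If $d\ge2$, then $\mathbb E_{\nu_{\rho_c}}[m_o^p]=\infty$ for every $p>2$.*

*(c) Growing degree: In the setting of Theorem 1, suppose that $\rho>0$ and that the degree tends to infinity. Put $\theta=\sigma(\min(\rho,\rho_c))$. Then $m_o\Rightarrow\xi$, where*
$$\sum_{k\ge0}\mathbb P(\xi>k)z^k=\frac w{2z}\Big(1-\theta z-\sqrt{(1-\theta z/\sigma_c)(1-\theta\sigma_cz)}\Big),$$
*and, as $k\to\infty$,*
$$\mathbb P(\xi>k)\sim\frac{w\sqrt{1-\sigma_c^2}}{4\sqrt\pi}\,k^{-3/2}\,(\theta/\sigma_c)^{k+1}.$$

The proof is in Section 5. Part (c) covers hypercubes and complete graphs. For $\rho\ge\rho_c$ its exponential factor disappears, and the tail exponent $3/2$ corresponds to the exponent $5/2$ for the mass function.

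### 3.3 State Space Collapse

For $z\in(0,1)$, define the fields
$$a^z=\frac{1-z^m}{1-z},\qquad b^z=a^z+ws.$$
We have $s\le a^z\le\min(m,(1-z)^{-1})$, and $a^z$ increases to $m$ as $z\uparrow1$. Limits in $z$ will be taken along rationals in $[1/2,1)$.

**Theorem 3.** *Consider a sequence of steady states with $\mathbb Em_o\le R$, on graphs with $n\to\infty$, where $n=\infty$ is allowed. Suppose that $m_o\Rightarrow\xi$, and put $r=\mathbb E\xi$. Then, along a subsequence,*
$$\mathbb P(\xi>0)+\frac{1+w}{w(1+R)^3}\,\limsup_{z\uparrow1}\,\limsup_{S\to\infty}\,\limsup_j\big(\mathbb E|P_Sa^z-r|\big)^2\le\sigma(r).$$

*Proof sketch:* We test stationarity against $a^z$ and against a quadratic form in $a^z$ built from a truncated Green function. We multiply both by a function of the local density, which changes slowly in space and time. Combining the two equations eliminates the nearest-neighbour correlation. The full proof is in Section 6.

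*Intuitive interpretation:* The variable $P_Sa^z$ measures the uncondensed density in a large region around $o$. If the occupation probability attains the bound $\sigma(r)$, this density must collapse to the constant $r$.

*Comparison with other collapse results:* The SSC in [8] is a uniform second-moment bound. Such a bound fails here, as Theorem 2(c) shows. Theorem 3 plays the role of the block estimates in hydrodynamic limits [6], but it needs no explicit reference measure.

## 4 Proof of Theorem 1

We start with two exact drift computations, both proved in Appendix A. The first will be used in Sections 5 and 6.

**Lemma 1 (Transform equation).** *Put $J^z=a^zPb^z-\frac wz(a^z-s)$. Then*
$$\mathcal La^z=\Delta b^z-(1-z)J^z. \tag{4}$$
*In a steady state with mean at most $R$, we have $\mathbb E|J^z|\le2wR/z$ and*
$$\mathbb E[a^zPb^z]=\frac wz\,\mathbb E[a^z-s]. \tag{5}$$

**Lemma 2 (Quadratic identities).** *On a finite graph, let $m^-\le m$ be a stationary invariant coupling with $N^-$ and $N$ particles. Put $h=m-m^-$, $e=s-s^-$ and $\varepsilon=(N-N^-)/n$. Then*
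$$\mathbb E[hP(h+we)]=w\,\mathbb E[e(h-1)]=\varepsilon^2+w\varepsilon\,\mathbb Ee-\frac1n\mathbb E[h^2+we]. \tag{6}$$

Taking $N^-=0$ gives the identity that Rajesh and Majumdar found on tori:
$$\frac1n\mathbb E[m^2+ws]=w\Big(1+\frac Nn\Big)\Big(\mathbb Es-\sigma\Big(\frac Nn\Big)\Big). \tag{7}$$

*Proof of Theorem 1.* It suffices to prove each assertion along a further subsequence of an arbitrary subsequence. For (3), this reduction uses monotonicity in $k$. By tightness, we may assume that $m_o\Rightarrow\xi$ and that the conclusion of Theorem 3 holds. Fatou's lemma gives $r:=\mathbb E\xi\le\rho$.

**Occupation probability.** Suppose that $\rho\le\rho_c$. By (7) and Theorem 3,
$$\sigma(\rho)\le\mathbb P(\xi>0)\le\sigma(r).$$
Since $\sigma$ increases strictly on $[0,\rho_c]$, we get $r=\rho$ and $\mathbb P(\xi>0)=\sigma(\rho)$.

Suppose instead that $\rho>\rho_c$. Compare with the system that has $\lfloor\rho_cn\rfloor$ particles on the same graph. Monotonicity, the previous case and Theorem 3 give
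$$\sigma_c\le\mathbb P(\xi>0)\le\sigma(r).$$
By (1), $r=\rho_c$ and $\mathbb P(\xi>0)=\sigma_c$.

In both cases the penalty in Theorem 3 must vanish. Therefore
$$r=\min(\rho,\rho_c),\qquad\lim_{z\uparrow1}\limsup_{S\to\infty}\limsup_j\mathbb E|P_Sa^z-r|=0. \tag{8}$$

**Largest pile.** Substituting the limit of $\mathbb Es$ in (7), and using (1), gives
$$\mathbb E\sum_x(m_x/n)^2\to(\rho-r)^2.$$
Put $y_x=(m_x-a^z_x)/n$ and $W=\sum_xy_x$. Since $0\le m_x/n-y_x\le1/(n(1-z))$, we also have $\mathbb E\sum_xy_x^2\to(\rho-r)^2$ for each fixed $z$.

The matrix $P_S$ preserves sums over sites. So (8) shows that $W\to\rho-r$ in $L^1$, as $j\to\infty$ and then $z\uparrow1$. The variables $W$ are uniformly bounded, and
$$\big(W-\max_xy_x\big)^2\le W^2-\sum_xy_x^2.$$
The expectation of the right side tends to zero in the same limit. It follows that $M_1/n\to\rho-r$ in $L^1$.

**Remaining piles.** For fixed $k$,
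$$\frac1n\mathbb E\sum_{i\ge2}M_i\mathbf 1\{M_i>k\}\le\frac{N-\mathbb EM_1+k}n-\mathbb E[m_o;\,m_o\le k]\longrightarrow r-\mathbb E[\x i;\,\xi\le k].$$
The limit is $\mathbb E[\xi;\xi>k]$, which tends to zero as $k\to\infty$. This proves (3) in every regime. When $\rho\le\rho_c$, we also have $\mathbb EM_1/n\to0$, which gives uniform integrability. ∎

## 5 Proof of Theorem 2

The lemmas of this section are proved in Appendix B.

### 5.1 Fixed dimension: Proof of Theorem 2(a)

**Lemma 3 (Ordering).** *Start $m$ and $\tilde m$ independently from two steady states on the same graph, with means at most $R$, and drive them by the same arrows. For $r\le\tilde r$, $z\in(0,1)$ and $S,t>0$,*
$$\frac1t\int_0^t\mathbb P\big(m_o(u)>\tilde m_o(u)\big)du\le\mathbb E|P_Sa^z-r|+\mathbb E|P_S\tilde a^z-\tilde r|+(1-z)R+\frac C{(1-z)\sqrt t},$$
*where $C$ depends only on $S$, $R$ and $w$.*

*Proof of Theorem 2(a).* Extend the torus steady states periodically to $\mathbb Z^d$. They are tight, and each limit point $\nu$ is a steady state. Put $r=\min(\rho,\rho_c)$. Jensen's inequality gives
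$$\mathbb E_\nu\big|\mathbb E_\nu[a^z\mid\mathcal I]-r\big|\le\mathbb E_\nu|P_Sa^z-r|.$$
Since $P_Sa^z$ is bounded and continuous, (8) implies that $\nu$ has density $r$. This proves existence for all densities up to $\rho_c$.

Next, consider any steady state of density $r$ on $\mathbb Z^d$. The kernel of $\Delta$ consists of the translation-invariant fields. By the spectral theorem, $P_Sa^z\to\mathbb E[a^z\mid\mathcal I]$ in $L^2$ as $S\to\infty$. This limit increases to $r$ as $z\uparrow1$.

Apply Lemma 3 to two steady states with densities $r\le\tilde r$. Let $t\to\infty$, then $S\to\infty$, then $z\uparrow1$. We obtain translation-invariant couplings in which $\mathbb P(m_o>\tilde m_o)$ is arbitrarily small. A weak limit of these is an ordered coupling. Taking $r=\tilde r$ proves uniqueness, and hence convergence on tori.

Finally, a steady state of density $\tilde r>\rho_c$ would dominate $\nu_{\rho_c}$, so it would satisfy $\mathbb Es\ge\sigma_c$. Theorem 3, applied to a constant sequence, gives $\mathbb Es\le\sigma(\tilde r)<\sigma_c$. No such state exists. ∎

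### 5.2 Critical tail: Proof of Theorem 2(b)

Run the stationary process with law $\nu_{\rho_c}$ for all real times. A *tracer* is a path that follows hop arrows and ignores chip arrows. Call a site *$A$-old at time $t$* if some tracer on $[t-A,t]$ ends at that site and sits on a nonempty pile throughout. Let $O_A$ be the event that $o$ is $A$-old at time zero, and put $\beta(A)=\mathbb P(O_A)$. These events decrease with $A$.

Let $q(T)$ be the probability that a simple random walk of rate $2+w$, started next to the origin, avoids the origin until time $T$. For $d\ge2$, there is $c>0$ such that $q(T)\ge c/\log(2+T)$ for all $T\ge0$ [3].

**Lemma 4 (Many piles are old).** *We have $\sum_{i\ge0}\sqrt{2^i\beta(2^i)}=\infty$.*

**Lemma 5 (Old piles are large).** *For $A,T>0$ and every integer $k\ge1$,*
$$q(T)\beta(A)\le\nu_{\rho_c}(m_o>k)+\beta(A)-\beta(A+T)+\frac{k\,\beta(A)}{\sqrt{wT}}.$$

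*Proof of Theorem 2(b).* Fix $0<\kappa<\min(1,p/2-1)$. By Lemma 4, the sequence $2^{i(1+\kappa)}\beta(2^i)$ is unbounded. Considering its record values, we find arbitrarily large $A$ with
$$\beta(2A)\ge\beta(A)/4,\qquad\beta(2A)\ge(2A)^{-1-\kappa}.$$

For such an $A$, put $q=q(A)$, $\ell=\lceil16/q\rceil$ and $T=A/\ell$. Divide $[A,2A]$ into $\ell$ intervals of length $T$. One of them, say $[A',A'+T]$, satisfies
$$\beta(A')-\beta(A'+T)\le\beta(A)/\ell\le q\,\beta(A')/4.$$
Apply Lemma 5 at $A'$ with $k=\lfloor q\sqrt{wT}/4\rfloor$. Since $q(T)\ge q$, we get
$$\nu_{\rho_c}(m_o>k)\ge q\,\beta(2A)/2.$$
Here $q=A^{-o(1)}$ and $k=A^{1/2-o(1)}$. Thus $\mathbb Em_o^p\ge A^{p/2-1-\kappa-o(1)}$ for arbitrarily large $A$. ∎

### 5.3 Growing degree: Proof of Theorem 2(c)

We use the Poincaré inequality for Poisson processes [10, Theorem 18.7]. If $F$ is a square-integrable function of a Poisson process with intensity $\mu$, and $D_\omega F$ is its change when the point $\omega$ is added, then
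$$\operatorname{Var}F\le\int\mathbb E(D_\omega F)^2\,\mu(d\omega).$$

*Proof of Theorem 2(c).* Work along a subsequence on which $m_o\Rightarrow\xi$ and (8) holds. Fix a function $f:\mathbb Z_+\to[0,1]$. We first show that $\operatorname{Var}((Pf(m))_o)\to0$.

Drive two independent steady-state samples by the same arrows, and fix $\eta>0$. Apply Lemma 3 in both directions and use (8). There is $t<\infty$ such that, for every large $j$, some time $u\le t$ satisfies $\mathbb P(m_o(u)\ne\tilde m_o(u))\le\eta$. Put $V=Pf(m(u))$ and $\tilde V=Pf(\tilde m(u))$. Then
$$\operatorname{Var}\big(\mathbb E[V_o\mid m(0)]\big)=\tfrac12\mathbb E\big(\mathbb E[V_o-\tilde V_o\mid m(0),\tilde m(0)]\big)^2\le\eta.$$

Adding one arrow in $[0,u]$ changes $m(u)$ on a random set $\mathcal D$. Initially at most two sites are affected, and each affected site affects another at rate at most $2(1+w)$. Comparison with a Yule process gives $\mathbb E|\mathcal D|^2\le C(t,w)$. Also,
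$$\sum_x(D_\omega V_x)^2\le|\mathcal D|\sum_{v\in\mathcal D}\sum_xP(x,v)^2=\frac{|\mathcal D|^2}{\deg}.$$
The arrows in $[0,u]$ have total intensity $n(1+w)u$. Averaging the Poincaré inequality over sites yields
$$\mathbb E\operatorname{Var}(V_o\mid m(0))\le(1+w)\,t\,C(t,w)/\deg\to0.$$
Since $\eta$ was arbitrary, the variance tends to zero.

Consequently, $\mathbb E[a^zPb^z]=\mathbb E[b^zPa^z]$ factorizes in the limit. By (5) and Theorem 1, the function $\alpha(z)=\lim_j\mathbb Ea^z=\sum_k\mathbb P(\xi>k)z^k$ satisfies
$$z\alpha(\alpha+w\theta)=w(\alpha-\theta).$$
This equation has exactly one solution that is analytic at zero. Since $\sigma_c+1/\sigma_c=2+4/w$, it is the stated one. Thus all subsequential limits agree. The dominant singularity is the square root at $z=\sigma_c/\theta$, and singularity analysis [4, Chapter VI] gives the tail. ∎

## 6 Proof of Theorem 3

The argument uses three claims, which are proved in Appendix C, and the following elementary bound, also proved there.

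**Lemma 6.** *On every graph, $\delta(t)\le1/n+5t^{-1/4}$ for $t\ge1$.*

Let $o'$ be a uniformly chosen neighbour of $o$. Pass to a subsequence along which $(m_o,m_{o'})\Rightarrow(\xi,\xi')$. We also require weak convergence of the spectral measures, with respect to $-\Delta$, of $s$ and of each $a^z$ with $z$ rational. A diagonal argument allows this, since for each field these are measures of bounded mass on $[0,2]$.

Fix $T\ge1$ and rationals $1/2\le\zeta<y<1$. For $z\in(y,1)$ and $S\ge T$, put
$$X=P_Sa^z,\qquad\bar s=P_Ss,\qquad\varphi=\frac1{1+X}.$$
In this section and Appendix C, $o(1)$ denotes a quantity whose absolute value has upper limit zero when **first $j\to\infty$, then $S\to\infty$, then $z\uparrow1$**. The parameters $T$, $y$ and $\zeta$ stay fixed in this limit.

Write $a=a^y$, $b=b^y$ and $c=a^2+ws$. Define
$$G=\int_0^TP_t\,dt,\qquad\gamma=G(o,o),\qquad G^\circ=G-\gamma I,\qquad P_T^\circ=P_T-\delta(T)I.$$
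Both $G^\circ$ and $P_T^\circ$ have nonnegative entries.

**Claim 1.** *Let $\chi$ be a fixed bounded Lipschitz function of $(X,\bar s)$. Let $K$ be a nonnegative symmetric invariant kernel that is bounded entrywise by $TP$, by $G$, or by some $P_t$ with $t\le S$. For fields $f,g$ that are bounded uniformly in $j$ and $S$,*
$$\mathbb E[\chi fKg]=\mathbb E[\chi gKf]+o(1).$$

**Claim 2.** *For $F=a$ and for $F=aG^\circ a$, we have $\mathbb E[\varphi\,\mathcal LF]=o(1)$.*

**Claim 3.** *At site $o$,*
$$\mathcal L(aG^\circ a)=(\Delta b)G^\circ a+aG^\circ\Delta b-\sum_vG(o,v)P(o,v)(c_o+c_v)+\mathcal E,$$
*where $\lim_{y\uparrow1}\limsup_j\mathbb E|\mathcal E|=0$ for each fixed $T$.*

**The nearest-neighbour correlation.** Claim 1 gives $\mathbb E[\varphi\Delta b]=o(1)$. By (4) and Claim 2, $\mathbb E[\varphi J^y]=o(1)$. Hence
$$\big|\mathbb E\big[\varphi\,(aPb-w(a-s))\big]\big|\le2wR(1-y)+o(1). \tag{9}$$

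**The long-range correlation.** Since $G\Delta=P_T-I$, we have
$$\sum_vG(o,v)P(o,v)=\gamma+\delta(T)-1.$$
The three claims therefore give
$$\big|\mathbb E\big[\varphi\,\big(aG^\circ\Delta b-(\gamma+\delta(T)-1)c\big)\big]\big|\le\tfrac12\mathbb E|\mathcal E|+o(1).$$
Using $ab-c=w(a-s)$, the expression multiplying $\varphi$ equals
$$aP_T^\circ b-(1-\delta(T))\,w(a-s)-\gamma\big(aPb-w(a-s)\big).$$
Since $\gamma\le T$ and $a\ge s$, (9) and Claim 3 yield
$$\mathbb E[\varphi\,aP_T^\circ b]\le w\,\mathbb E[\varphi(a-s)]+\eta_T(y)+o(1), \tag{10}$$
where $\eta_T(y)\to0$ as $y\uparrow1$.

**Passing to local densities.** Since $a\le a^z$, Claim 1 with $K=P_S$ gives
$$\mathbb E[\varphi(a-s)]\le\mathbb E[\varphi(X-\bar s)]+o(1). \tag{11}$$

For the left side of (10), put $M=1/(1-\zeta)$ and $B=P_{T/2}a^\zeta$, so that $0\le B\le M$. Positivity of $P_T^\circ$ implies
$$aP_T^\circ b\ge a^\zeta P_Tb^\zeta-\delta(T)M(M+w).$$
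Claim 1 with $K=P_{T/2}$ gives
$$\mathbb E[\varphi\,a^\zeta P_Tb^\zeta]=\mathbb E\big[\varphi\,(B^2+wBP_{T/2}s)\big]+o(1).$$
Let $\mu$ be the limiting spectral measure of $s$. By the spectral theorem,
$$\|P_{T/2}s-\bar s\|_2=\omega(T)+o(1),\qquad\omega(T)^2=\int_{(0,2]}e^{-T\lambda}\mu(d\lambda).$$
Note that $\omega(T)\to0$ as $T\to\infty$. We may thus replace $P_{T/2}s$ by $\bar s$ at a cost of $wM\omega(T)+o(1)$.

Put $\chi=\varphi(2X+w\bar s)$. This is a Lipschitz function of $(X,\bar s)$ with values in $[0,2+w]$. Since $B^2\ge2XB-X^2$,
$$\varphi(B^2+wB\bar s)\ge\chi B-\varphi X^2.$$
Let $r_\zeta=\lim_j\mathbb Ea^\zeta$, which increases to $r$ as $\zeta\uparrow1$. Two more applications of Claim 1 give
$$\mathbb E[\chi(X-B)]=\mathbb E[\chi(a^z-a^\zeta)]+o(1)\le(2+w)(r-r_\zeta)+o(1).$$

Combining these estimates with (10) and (11), we obtain
$$\begin{aligned}\mathbb E\big[\varphi\,\big(X^2+wX\bar s-w(X-\bar s)\big)\big]\le{}&\eta_T(y)+\delta(T)M(M+w)+wM\omega(T)\\&+(2+w)(r-r_\zeta)+o(1).\end{aligned}$$
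The left side equals $w(\mathbb Es-\mathbb E\sigma(X))$, which does not involve $y$, $T$ or $\zeta$. Take the iterated upper limit that defines $o(1)$. Then let $y\uparrow1$, next $T\to\infty$ using Lemma 6, and finally $\zeta\uparrow1$. This proves
$$\mathbb Es\le\mathbb E\sigma(X)+o(1).$$

Finally, $\mathbb EX=r+o(1)$, and the Cauchy–Schwarz inequality gives
$$(\mathbb E|X-r|)^2\le(1+R)\,\mathbb E\frac{(X-r)^2}{1+X}.$$
The theorem follows from (2), since $r\le R$ and $\mathbb Es\to\mathbb P(\xi>0)$. ∎

## References

[1] E. D. Andjel. Invariant measures for the zero range process. *Ann. Probab.* 10 (1982).

[2] I. Armendáriz and M. Loulakis. Thermodynamic limit for the invariant measures in supercritical zero range processes. *Probab. Theory Related Fields* 145 (2009).

[3] A. Dvoretzky and P. Erdős. Some problems on random walk in space. *Proc. Second Berkeley Symposium* (1951).

[4] P. Flajolet and R. Sedgewick. *Analytic Combinatorics.* Cambridge University Press, 2009.

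[5] S. Grosskinsky, G. M. Schütz and H. Spohn. Condensation in the zero range process: stationary and dynamical properties. *J. Stat. Phys.* 113 (2003).

[6] M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. *Comm. Math. Phys.* 118 (1988).

[7] D. Hurtado-Lange and S. T. Maguluri. Transform methods for heavy-traffic analysis. *Stochastic Systems* 10 (2020).

[8] P. R. Jhunjhunwala, M. Zubeldia and S. T. Maguluri. Join-the-Shortest Queue with abandonment: critically loaded and heavily overloaded regimes. arXiv:2211.15050 (2022).

[9] P. L. Krapivsky and S. Redner. Transitional aggregation kinetics in dry and damp environments. *Phys. Rev. E* 54 (1996).

[10] G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

[11] T. M. Liggett. Coupling the simple exclusion process. *Ann. Probab.* 4 (1976).

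[12] S. N. Majumdar, S. Krishnamurthy and M. Barma. Nonequilibrium phase transitions in models of aggregation, adsorption, and dissociation. *Phys. Rev. Lett.* 81 (1998).

[13] S. A. Matveev, P. L. Krapivsky, A. P. Smirnov, E. E. Tyrtyshnikov and N. V. Brilliantov. Oscillations in aggregation-shattering processes. arXiv:1708.01604 (2017).

[14] T. Rafferty, P. Chleboun and S. Grosskinsky. Monotonicity and condensation in homogeneous stochastic particle systems. *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018).

[15] R. Rajesh and S. N. Majumdar. Exact phase diagram of a model with aggregation and chipping. *Phys. Rev. E* 63, 036114 (2001).

## A Proof of lemmas for Theorem 1

*Proof of Lemma 1.* An incoming hop from $v$ increases $a^z_x$ by $z^{m_x}a^z_v$, and an incoming chip increases it by $z^{m_x}s_v$. An outgoing hop decreases it by $a^z_x$. An outgoing chip decreases it by
$$s_xz^{m_x-1}=\big(s_x-(1-z)a^z_x\big)/z.$$
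Since $z^m=1-(1-z)a^z$, we get
$$\mathcal La^z=\big(1-(1-z)a^z\big)Pb^z-a^z-\frac wz\big(s-(1-z)a^z\big).$$
This rearranges to (4). Taking expectations and using $\mathbb E\Delta b^z=0$ gives (5). The field $J^z$ is then a difference of two nonnegative fields, each of mean at most $wR/z$. ∎

*Proof of Lemma 2.* A hop from $x$ moves $h_x$ units of $h$, and a chip moves $e_x\in\{0,1\}$ units. Let $K$ be any real function of the matrix $P$. It is symmetric, and by transitivity both $K$ and $K\Delta$ have constant diagonal. Therefore
$$\sum_vP(x,v)\big(K(x,x)+K(v,v)-2K(x,v)\big)=-2(K\Delta)(o,o).$$
It follows that
$$\mathcal L(h^{\mathsf T}Kh)=2h^{\mathsf T}K\Delta(h+we)-2(K\Delta)(o,o)\sum_x(h_x^2+we_x).$$
The expectation of this expression is zero. The choice $K=I$ gives the first equality in (6).

For the second, let $\Pi$ be the matrix with all entries $1/n$, and choose $K=\int_0^\infty(P_t-\Pi)\,dt$. Then $K\Delta=\Pi-I$, so
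$$0=\varepsilon(\varepsilon+w\mathbb Ee)-\mathbb E[h^2+whe]+(1-1/n)\,\mathbb E[h^2+we].$$
Rearranging completes the proof. ∎

## B Proof of lemmas for Theorem 2

*Proof of Lemma 3.* Put $I^+=\mathbf 1\{m>\tilde m\}$ and $I^-=\mathbf 1\{m<\tilde m\}$. Let $g_k(u)=\langle I^+,P^kI^-\rangle$, evaluated at time $u$. Note that $g_0=0$.

No arrow increases the sum of $|m-\tilde m|$ over its two endpoints. A hop between discrepancies of opposite sign decreases that sum by at least two. Initially $\mathbb E|m_o-\tilde m_o|\le2R$, so mass transport gives $\int_0^\infty g_1\,du\le R$.

Arrows touch a given pair of sites at total rate at most $4(1+w)$. A hop from a positive discrepancy onto a site without discrepancy creates a positive discrepancy there. Hence, for all sites $x$ and $v$,
$$\mathcal L(I^+_xI^-_v)\ge-4(1+w)I^+_xI^-_v+(PI^+)_x(1-I^+_x-I^-_x)I^-_v.$$
Summing against $P^k(x,v)$ and taking expectations gives
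$$g_k'\ge g_{k+1}-(5+4w)g_k-g_1.$$
Since $0\le g_k\le1$, induction yields $\int_0^\infty g_k\,du\le(1+R)(7+4w)^k$. Expanding $P_{2S}$ in powers of $P$, we conclude that
$$\int_0^\infty\langle P_SI^+,P_SI^-\rangle\,du\le C(S,R,w)^2. \tag{12}$$

Now put $f=a^z-\tilde a^z$. We have $z^{\tilde m}I^+\le f^+$, so $\mathbb EI^+\le\mathbb Ef^++(1-z)R$. Also,
$$P_Sf^+=(P_Sf)^++\min(P_Sf^+,P_Sf^-),\qquad f^\pm\le I^\pm/(1-z).$$
Since $r\le\tilde r$, these facts and the Cauchy–Schwarz inequality give
$$\mathbb Ef^+\le\mathbb E|P_Sa^z-r|+\mathbb E|P_S\tilde a^z-\tilde r|+\frac{\langle P_SI^+,P_SI^-\rangle^{1/2}}{1-z}.$$
The first two terms on the right do not depend on time. Averaging over $[0,t]$ and using (12) finishes the proof. ∎

*Proof of Lemma 4.* Fix $\varepsilon\in(0,\rho_c)$. On tori, take stationary invariant ordered couplings with $\lfloor(\rho_c-\varepsilon)n\rfloor$ and $\lfloor\rho_cn\rfloor$ particles. By Theorem 2(a), a limit point is a stationary invariant coupling $m^-\le m$ of $\nu_{\rho_c-\varepsilon}$ and $\nu_{\rho_c}$. Define $h$ and $e$ as in Lemma 2. Theorem 1 and (1), together with Fatou's lemma applied to (6), give
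$$\mathbb Eh=\varepsilon,\qquad w\,\mathbb Ee\le\varepsilon^2,\qquad\mathbb E[hP(h+we)]\le(1+\rho_c)\varepsilon^2.$$

Regard $h_x$ as a number of labelled surplus particles. They all follow hop arrows. At a chip arrow from a site with $e_x=1$, one of them, chosen uniformly, moves. Per site, surplus particles are chipped at rate $w\mathbb Ee$. Unordered pairs of them are brought together at rate $\mathbb E[hP(h+we)]$.

A surplus particle that is not chipped during $(-A,0]$ follows a tracer on a nonempty pile. It therefore ends at an $A$-old site. Now consider two surplus particles that share a site at time zero and were not brought together during $(-A,0]$. They were together throughout, so neither was chipped, and their site is $A$-old.

Send each surplus particle at a site that is not $A$-old to the location of its last chip. Send each pair at such a site to the location of its last meeting. Mass transport gives
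$$\mathbb E[h_o;O_A^c]\le\varepsilon^2A,\qquad\mathbb E[h_o(h_o-1);O_A^c]\le2(1+\rho_c)\varepsilon^2A.$$
In particular, $\mathbb E[h_o^2;O_A^c]\le(3+2\rho_c)\varepsilon^2A$.

Suppose that the series in the lemma converges. Then $\beta(A)\to0$. For any integer $\ell\ge0$, split $\mathbb Eh_o$ over the events $O_{2^\ell}^c$ and $O_{2^i}\setminus O_{2^{i+1}}$, $i\ge\ell$. The Cauchy–Schwarz inequality gives
$$\varepsilon\le\varepsilon^22^\ell+\varepsilon\sqrt{6+4\rho_c}\,\sum_{i\ge\ell}\sqrt{2^i\beta(2^i)}.$$
The function $\beta$ does not depend on $\varepsilon$. Divide by $\varepsilon$, let $\varepsilon\downarrow0$, and then let $\ell\to\infty$. This gives $1\le0$, a contradiction. ∎

*Proof of Lemma 5.* Assume $\beta(A)>0$, and condition on $O_A$. The arrows after time zero keep their law. Let $Y$ be the tracer started at $o$ at time zero, and put $H(t)=m_{Y(t)}(t)$. Define
$$F=\min(H(T),k)\,\mathbf 1\{H>0\text{ on }[0,T]\}.$$
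Let $\mathcal B$ be the event that $H$ vanishes somewhere in $[0,T]$ or that $H(T)>k$.

The hop arrows determine $Y$. Given them, the chip arrows leaving $Y(t)$ for $t\in[0,T]$ form a Poisson process $\mathcal S$ of rate $w$ with uniform directions. It is independent of the other chip arrows.

Add one arrow to $\mathcal S$ at time $t$, in a uniform direction, and let $D_tF$ be the resulting change in $F$. Let $Z$ start at the target of this arrow. It follows hop arrows, and it follows a chip arrow exactly when the original pile at its position is empty.

If $H$ has already vanished, then $D_tF=0$. Otherwise, the modified configuration equals the original with one particle moved from $Y$ to $Z$. This description remains valid until one of the following happens:

- The paths $Z$ and $Y$ meet, after which the two configurations agree.
- The modified pile at $Y$ becomes empty, in which case the modified value of $F$ is zero.

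Thus $D_tF\le0$ always. Moreover, $D_tF\le-1$ if $\mathcal B$ fails and $Z$ avoids $Y$ on $[t,T]$.

Until it hits zero, $Z-Y$ jumps in uniform directions at a predictable rate of at most $2+w$. It is therefore a time-changed simple random walk, and it avoids zero on $[t,T]$ with probability at least $q(T)$. The Mecke formula [10, Theorem 4.1] now gives
$$\mathbb E\big[F\,(|\mathcal S|-wT)\mid O_A\big]=w\int_0^T\mathbb E[D_tF\mid O_A]\,dt\le-wT\big(q(T)-\mathbb P(\mathcal B\mid O_A)\big).$$
Since $0\le F\le k$, the left side is at least $-k\sqrt{wT}$. Hence
$$q(T)\le\mathbb P(\mathcal B\mid O_A)+k/\sqrt{wT}. \tag{13}$$

Consider a site that is $(A+T)$-old at time $T$ and holds at most $k$ particles. It is the endpoint of a tracer that leaves an $A$-old site at time zero and for which the corresponding event $\mathcal B$ fails. Mass transport gives
$$\mathbb P(O_A\setminus\mathcal B)\ge\beta(A+T)-\nu_{\rho_c}(m_o>k).$$
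Multiplying (13) by $\beta(A)$ and inserting this bound proves the lemma. ∎

## C Proof of Lemma 6 and of the claims for Theorem 3

*Proof of Lemma 6.* Let $k$ be the degree. Since $P^i(o,o)\le1/k$ for $i\ge1$, we have $\delta(t)\le e^{-t}+1/k$. This suffices when $k\ge t^{1/4}$.

Otherwise, put $f_x=P_{t/2}(x,\cdot)$, so that
$$\|f_x-f_v\|_{\ell^2}^2=2\big(\delta(t)-P_t(x,v)\big).$$
The average of this quantity over the neighbours $v$ of $x$ is $-2\delta'(t)$, which is at most $2/t$ by the spectral theorem. Thus it is at most $2k/t$ on every edge. The triangle inequality gives $P_t(o,v)\ge\delta(t)-\ell^2k/t$ for all $v$ within distance $\ell$ of $o$. There are at least $\min(\ell,n)$ such sites, so
$$\delta(t)\le1/n+1/\ell+\ell^2k/t.$$
Take $\ell=\lceil t^{1/4}\rceil$. ∎

*Proof of Claim 1.* By mass transport, the difference between the two expectations is
$$\mathbb E\sum_vK(o,v)(\chi_o-\chi_v)f_og_v.$$
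It suffices to show that $\mathbb E\sum_vK(o,v)|\chi_o-\chi_v|$ tends to zero as $j\to\infty$ and then $S\to\infty$, uniformly over $K=P$ and $K=P_t$ with $t\le S$.

For these kernels, the bound $\lambda\le3(1-e^{-\lambda})$ on $[0,2]$ gives
$$\mathbb E\sum_vK(o,v)(X_o-X_v)^2=2\langle X,(I-K)X\rangle\le6\int e^{-2S\lambda}(1-e^{-S\lambda})\,\mu_j^z(d\lambda),$$
where $\mu_j^z$ is the spectral measure of $a^z$. Let $j\to\infty$ using weak convergence, and then $S\to\infty$ using dominated convergence. The limit is zero. The same argument applies to $\bar s$, and $\chi$ is Lipschitz in $(X,\bar s)$. ∎

*Proof of Claim 2.* An arrow from $x$ to $v$ changes $X_o$ by at most $(P_S(o,x)+P_S(o,v))/(1-z)$. By Lemma 6,
$$\Gamma(\varphi,\varphi)\le\Gamma(X,X)\le\frac{4(1+w)\delta(2S)}{(1-z)^2}=o(1).$$
The operator $\Delta P_S$ has norm at most $1/S$. Lemma 1 therefore gives
$$\mathbb E|\mathcal LX|\le\frac{(1-z)^{-1}+w}S+4wR(1-z)=o(1).$$
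Taylor's formula yields $|\mathcal L\varphi|\le|\mathcal LX|+\Gamma(X,X)$, so $\mathbb E|\mathcal L\varphi|=o(1)$.

For either choice of $F$, an arrow from $x$ to $v$ changes $F_o$ by at most
$$C(y,T)\big(\mathbf 1\{o\in\{x,v\}\}+G(o,x)+G(o,v)\big).$$
Hence both $F$ and $\Gamma(F,F)$ are bounded by constants depending only on $y$, $T$ and $w$. Stationarity applied to $\varphi F$, followed by the Cauchy–Schwarz inequality, gives
$$\mathbb E[\varphi\mathcal LF]=-\mathbb E[F\mathcal L\varphi]-\mathbb E\,\Gamma(\varphi,F)=o(1).$$
∎

*Proof of Claim 3.* Put $u=(1-y)a=1-y^m$. Then $0\le u\le1$ and $\mathbb Eu\le(1-y)R$. For $v\ne o$, only arrows between $o$ and $v$ change both piles. Thus
$$\Gamma(a_o,a_v)=-P(o,v)\Big[(a_o^2+ws_oy^{m_o-1})(1-u_v)+(a_v^2+ws_vy^{m_v-1})(1-u_o)\Big].$$
Since $a_o^2u_v=a_oa_vu_o$ and $s(1-y^{m-1})\le u$,
$$\big|\Gamma(a_o,a_v)+P(o,v)(c_o+c_v)\big|\le P(o,v)(a_oa_v+2w)(u_o+u_v).$$

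Apply the product rule to $aG^\circ a$ and substitute (4). This gives the asserted formula, and mass transport bounds its error by
$$\mathbb E|\mathcal E|\le2\,\mathbb E\big[|J^y|\,Gu\big]+2T\,\mathbb E[(a_oa_{o'}+2w)u_o]\le C(w)\,\mathbb E[(1+a_o+a_oa_{o'})U].$$
Here $U=(Gu)_o+Tu_o$ satisfies $0\le U\le2T$ and $\mathbb EU\le2T(1-y)R$.

Split the last expectation according to whether $m_o+m_{o'}\le k$. For fixed $y$ the field $a$ is bounded, so convergence of $(m_o,m_{o'})$ gives
$$\limsup_j\mathbb E|\mathcal E|\le2TC(w)\Big((1+k+k^2)(1-y)R+\mathbb E[1+\xi+\xi\xi';\,\xi+\xi'>k]\Big).$$
The transform equation (5) gives $\mathbb E[a_oa_{o'}]\le wR/y$. Letting $j\to\infty$ and then $y\uparrow1$ shows that $\mathbb E[\xi\xi']\le wR$. The bound above therefore tends to zero when we let $y\uparrow1$ and then $k\to\infty$. ∎
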